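\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\GG}{\mathsf{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{^{\mathsf T}}
\DeclareMathOperator{\nbdc}{nbdc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}

\title[A product bound for Ridout approximations]{A product bound for Ridout approximations,
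and the exponent $2/3$ for the digits of $\sqrt2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{MSC 11J68, 11A63, 11K16}

\begin{document}

\begin{abstract}
Bailey, Borwein, Crandall and Pomerance (2004) proved that an algebraic irrational number of
degree $D$ has $\gg N^{1/D}$ ones among its first $N$ binary digits. We improve this exponent for
every algebraic irrational. In every base, a quadratic irrational has $\gg(N/\log N)^{2/3}$ digit
changes, and hence as many nonzero digits, among its first $N$ digits. The constant is effective.
For a totally real number of degree $D$ we obtain every exponent below $2/(D+1)$. It follows that
$\sum2^{-n_k}$ is not quadratic if $n_k\gg k^2$, as Erd\H{o}s suggested. The source of these
results is a new quantitative form of Ridout's theorem: for a system with two targets, the product
of the exponents of $t$ approximations is at most $100\sqrt t$. The heights need not be widely
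separated, and the order $\sqrt t$ is best possible. The proof replaces Roth's lemma by a zero
estimate built from Gaussian averages and random lattices.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Counting approximations}
Let $\xi$ be a real algebraic irrational number and $b\ge2$ an integer. By Ridout's theorem
\cite{Ri57}, the inequality $|\xi-p/b^k|\le b^{-(1+\delta)k}$ has finitely many solutions for each
$\delta>0$. The interval result of Evertse and Ferretti \cite{EF13} confines the large exponents
$k$ to about $\delta^{-2}$ intervals, each of ratio about $\delta^{-1}$. Stephan \cite{Ste26} made
these intervals uniform in the weights of the system, and singled out the factor $\delta^{-2}$ as
the obstacle to further progress on the complexity of the digits of $\xi$.

Since $O(\log N)$ such intervals cover $[1,N]$, these results say nothing about the first $N$
digits once $\delta$ is smaller than $(\log N)^{-1/2}$. This is why they gain only powers of
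$\log N$.

\subsection*{The product bound}
Theorem~\ref{thm:P} below remains nontrivial when $\delta$ is a negative power of $N$. For a
quadratic integer $\xi$ it reads as follows. Let $x_1,\dots,x_t$ be fractions whose denominators
$e^{d_i}$ are powers of $b$, and write $|\xi-x_i|=e^{-a_i}$. If
\[
  Ct\log N\le d_1<a_1\le d_2<a_2\le\dots\le d_t<a_t\le N,
\]
where $C=C(\xi)$ is effective, then
\[
  \frac{a_1}{d_1}\cdot\frac{a_2}{d_2}\cdots\frac{a_t}{d_t}\le100\sqrt t .
\]
In particular, if every exponent $a_i/d_i$ is at least $1+\delta$, with $\delta\le1/2$, then
$t\ll\delta^{-1}\log\delta^{-1}$. The proof has two parts.
\begin{itemize}
\item We form an interpolation determinant at points $y\otimes c+g$, where $y=(\xi-x_i)_i$ and
  $c,g$ have small height. At every place these points fall into clusters, and clustering makes
  the determinant small. The set of the $g$ is almost invariant under the relevant translations
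  by $\xi-\xi'$, so the conjugate $\xi'$ costs almost nothing.
\item The net gain is tiny, so we need a zero estimate that matches the count of parameters almost
  exactly. We obtain it by averaging the Laplacian of $\log|F|$ against a chain of Gaussian
  measures. The chain exists because the numbers $d_i$ and $a_i$ interlace.
\end{itemize}

\subsection*{Digit bounds}
Write $\xi=\lfloor\xi\rfloor+\sum_{j\ge1}\xi_jb^{-j}$ in base $b$. Bugeaud and Evertse \cite{BE08}
measure the complexity of this expansion in two ways: by its number of blocks, and by its number of
digit changes
\[
  \nbdc(N,\xi,b)=\#\{1\le k\le N:\xi_k\ne\xi_{k+1}\}.
\]
At least $\frac12\nbdc(N,\xi,b)$ of the first $N+1$ digits are nonzero. Borel's conjecture
\cite{Bo50} predicts that both counts grow linearly.

\begin{theoremA}
Let $\xi$ be a real quadratic irrational and $b\ge2$. There are effective $c>0$ and $N_0$ such that
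\[
  \nbdc(N,\xi,b)\ge c\,\Bigl(\frac N{\log N}\Bigr)^{2/3}\qquad\text{for all }N\ge N_0 .
\]
In particular, there are $\gg(N/\log N)^{2/3}$ ones among the first $N$ binary digits of $\sqrt2$.
\end{theoremA}

\begin{theoremB}
Let $\xi$ be a real algebraic number of degree $D\ge2$, and let $D_\infty$ be the number of
archimedean places of $\Q(\xi)$. Put $\tau=2/(D+1)$ if $\xi$ is totally real, and $\tau=1/D_\infty$
otherwise. For every $b\ge2$ and $\delta>0$,
\[
  \nbdc(N,\xi,b)\ge N^{\tau-\delta}\qquad\text{for all large }N.
\]
\end{theoremB}

We always have $\tau>1/D$. For every cubic irrational, $\tau=1/2$.

\begin{theoremC}
Let $n_1<n_2<\cdots$ be positive integers with $\limsup n_k/(k^{3/2}\log k)=\infty$, and let
$(e_k)$ be a bounded sequence of integers. Then $\sum_ke_kb^{-n_k}$ is not a quadratic irrational.
\end{theoremC}

\subsection*{The limit of the method}
With $t$ digit changes, the product bound gives $N/(t\log N)\ll\sqrt t$, whence the exponent
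$2/3$. The factor $\sqrt t$ in Theorem~\ref{thm:P} cannot be lowered (Remark~\ref{rem:sharp}). Our
results concern the second notion of complexity in \cite{BE08}. We do not improve the bounds of
\cite{Ste26} for the number of blocks (Remark~\ref{rem:blocks}).

\subsection*{Prior work}
The lower bound $\gg N^{1/D}$ for the number of nonzero digits is due to Bailey, Borwein, Crandall
and Pomerance \cite{BBCP04}; see \cite{AF12} for arbitrary bases. For $\sqrt2$ in base $2$,
Vandehey \cite{Va17} obtained $(1+o(1))\sqrt{2N}$. These arguments look for gaps in the $D$-fold
sumset of the positions of the nonzero digits. As far as we know, no larger exponent has been
proved for any algebraic irrational. For digit changes, Bugeaud and Evertse
\cite[Thm.~3.1]{BE08} proved $\nbdc\gg(\log N)^{3/2}(\log\log N)^{-1/2}$, and Kaneko \cite{Ka12}
reached the exponent $1/D$ under a divisibility condition on the minimal polynomial. Erd\H{o}s
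\cite{Er88} proposed proving that $\sum2^{-n_k}$ is not quadratic when $n_k>ck^2$. Luca
\cite{Lu05} treated the case where $n_k$ is a quadratic polynomial in $k$.

Interpolation determinants are due to Laurent \cite{La94}. Determinants of weighted jets at
clustering points appear in the proof that $\pi$ has irrationality exponent $2$ \cite{OAI26}, and
at finite places in \cite{Yu26}; there the weights are widely separated. Zero estimates by means
of the mass of $\Delta\log|F|$ go back to Bombieri and Lang \cite{BL70}, and good lattices were
used for a related purpose by Lazarsfeld \cite{Laz96}. Lemma~\ref{lem:model} adapts the classical
theory of rank-one perturbations \cite{Go73}. Lemma~\ref{lem:soft} is a form of Wyner's soft
covering lemma \cite{Wy75}, and the random lattices are those of \cite{Lo97}.

\section{The product bound}\label{sec:P}

Let $K\subset\CC$ be a number field and $v_0$ the place given by this inclusion. The absolute
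values $|\cdot|_v$ extend the usual ones on $\Q$, and $n_v=[K_v:\Q_v]/[K:\Q]$. A \emph{system}
consists of reals $\theta_v$, almost all zero, and of an algebraic integer $\omega_v\in K$, the
\emph{target}, for each $v$ with $\theta_v>0$. We require
\[
  \theta_{v_0}=1,\qquad\omega_{v_0}=0,\qquad\sum_vn_v\theta_v=0 .
\]
Put $\Theta=\sum_{\theta_v>0}n_v\theta_v$, and fix $H\ge2$ with $\Theta\ge1/H$. A \emph{solution of
type $(d,a)$} is a real number $y\in K$ with
\begin{equation}\label{eq:sol}
  |y-\omega_v|_v\le e^{-\theta_va}\quad(\theta_v>0),\qquad
  |y|_v\le e^{-\theta_vd}\quad(\theta_v\le0),\qquad |y|\ge e^{-a}/H .
\end{equation}

\begin{theorem}\label{thm:P}
Suppose that every target is $0$ or $\omega$, where $\omega\in K$ is a real algebraic integer with
$|\omega|\ge1/H$ whose conjugates have modulus at most $H$. There is an effective $C=C(H)$ with the
following property. Let $N\ge3$ be an integer, and let $y_1,\dots,y_t$ be solutions of types
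$(d_i,a_i)$ with
\begin{equation}\label{eq:hyp}
  Ct\log N\le d_1<a_1\le d_2<a_2\le\dots\le d_t<a_t\le N .
\end{equation}
Then $\prod_{i=1}^ta_i/d_i\le100\sqrt t$.
\end{theorem}

We begin with a reduction. Arrange the numbers $\log(a_i/d_i)$ in decreasing order, and let $m$ be
the largest index such that the $m$-th of them is at least $1/(2m)$. If there is no such index,
their sum is at most $\frac12(1+\log t)$ and we are done. Otherwise the terms after the $m$-th add
up to at most $\frac12\log(t/m)$. So we keep only the $m$ corresponding solutions, renumber them by
increasing $d_i$, and seek a contradiction from
\begin{equation}\label{eq:red}
  \log\frac{a_i}{d_i}\ge5\eps\quad(1\le i\le m),\qquad
  \prod_{i=1}^m\frac{a_i}{d_i}>100\sqrt m,\qquad\text{where }\eps=\frac1{10m}.
\end{equation}
In Sections~\ref{sec:zero} and~\ref{sec:det} the implied constants are effective and depend only on
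$H$, and $C$ is large in terms of them. Note that $N\ge C$, $m\le N$ and
$\eps d_1\ge\frac C{10}\log N$. We put
\[
  \eta=N^{-10},\qquad n=N^{100},\qquad r_*=L=N^{200},\qquad y=(y_1,\dots,y_m)\tr,\qquad
  \one=(1,\dots,1)\tr .
\]

Our polynomials $F$ are functions on the space $\CC^{m\times n}$ of matrices, and $\sigma\otimes c$
is the matrix $\sigma c\tr$. For weights $w\in\R_{>0}^m$ and a multi-index $\beta=(\beta_{il})$ put
$\langle w,\beta\rangle=\sum w_i\beta_{il}$ and $|\beta|=\sum\beta_{il}$. We write $\deg_wF$ for
the largest weight of a monomial of $F$, and $\ord_w(F,z)$ for the smallest weight of a monomial in
the Taylor expansion of $F$ at $z$.

\section{The zero estimate}\label{sec:zero}

This section proves the following.

\begin{proposition}\label{prop:zero}
There are weights $u_i=a_i+O(\log N)$ and a finite family $\Gamma$ of points
$\gamma=y\otimes c+g$ with the properties below. Here $c\in\Z^n$, the entries of $g$ are integers
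of $K$, and all conjugates of the entries of $c$ and $g$ are bounded by $N^{O(1)}$. Put
$I=\sum_i\log(u_i/d_i)$.
\begin{itemize}
\item[(a)] $\Gamma$ has at most $\exp\bigl(n(I-m\eps+N^{-7})\bigr)$ members.
\item[(b)] The vector $c$ takes at most $\exp\bigl(n(\frac12m\eps+N^{-7})\bigr)$ values.
\item[(c)] For each target, $\omega_v\one\otimes c+g$ takes at most
  $\exp\bigl(n(I-\frac32m\eps+\frac1{100}\eps)\bigr)$ values.
\item[(d)] Consider the matrix with entries $\binom\alpha\beta\gamma^{\alpha-\beta}$, with columns
  indexed by the $\alpha$ with $\langle d,\alpha\rangle\le L$, and rows by the $(\gamma,\beta)$
  with $\gamma\in\Gamma$ and $\langle u,\beta\rangle<Le^{\eps+N^{-6}}$. Its rank is at least half
  the number of its columns.
\end{itemize}
\end{proposition}

\subsection{Gaussian averages}
A \emph{state} is a triple $\GG=(U,V;\Omega)$ of real positive definite $m\times m$ matrices. It
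defines a random matrix $Z=P+iQ\in\CC^{m\times n}$. The columns of $P$ and $Q$ are independent
centred real Gaussian vectors, with covariance $U$ for $P$ and $V$ for $Q$. Let $g_\GG$ be the
density of $Z$, and put
\[
  \Delta_\Omega=\sum_{l=1}^n\sum_{j,k=1}^m\Omega_{jk}
  \Bigl(\frac{\partial^2}{\partial P_{jl}\partial P_{kl}}+\frac{\partial^2}{\partial Q_{jl}\partial Q_{kl}}\Bigr).
\]
Fix a polynomial $F\ne0$. Since $\log|F|$ is plurisubharmonic, $\Delta_\Omega\log|F|$ is a positive
measure, and it increases with $\Omega$. The \emph{flux} of $\GG$ is the function
\[
  \Phi_\GG=g_\GG*\Delta_\Omega\log|F|\ \ge0 .
\]

The linear flow
\begin{equation}\label{eq:flow}
  \dot P=-\Omega V^{-1}Q,\qquad\dot Q=\Omega U^{-1}P
\end{equation}
preserves volume and the trace of $P\tr U^{-1}P+Q\tr V^{-1}Q$. So it preserves the law of $Z$. Each
orbit $Z(t)=P(t)+iQ(t)$ extends to an entire function of $t$. We say that $\GG$ has \emph{growth}
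$w$ if the $j$-th row of $Z(-is)$ is $O_\GG(e^{w_js}\|Z\|)$ as $s\to+\infty$, for every $j$. We say
that it has \emph{decay} $w$ if the same bounds hold as $s\to-\infty$.

For an invertible real matrix $B$ and weights $w$, let $\GG(B,w)$ be the state with
\[
  \Omega=BB\tr,\qquad U=V=B\diag(w_j^{-1})B\tr .
\]
Write $e^{sw}=\diag(e^{sw_j})$. For this state $Z(-is)=Be^{sw}B^{-1}Z$. Hence it has decay $w$ if
the weights increase and $B$ is upper triangular.

\begin{lemma}\label{lem:flux}
Let $z\in\CC^{m\times n}$.
\begin{itemize}
\item[(i)] If $\GG$ has decay $u$, then $\Phi_\GG(z)\ge\ord_u(F,z)$.
\item[(ii)] If $\GG$ has growth $w$, then $\Phi_\GG(z)\le\deg_wF$.
\item[(iii)] The flux of $\GG(Be^{sw},w)$ at $z$ is a nondecreasing function of $s$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $t\mapsto\E\log|F(z+Z(t))|$ is subharmonic and does not depend on
$\operatorname{Re}t$. So $f(s)=\E\log|F(z+Z(-is))|$ is convex. By \eqref{eq:flow},
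\[
  Z(-is)=Z+s(\Omega U^{-1}P+i\Omega V^{-1}Q)+O_\GG(s^2\|Z\|).
\]
Thus at $s=0$ the covariances of the real and of the imaginary part have derivative $2\Omega$, and
their cross covariance has derivative $0$. By the heat equation the density has derivative
$\Delta_\Omega g_\GG$, and so $f'(0)=\Phi_\GG(z)$.

In case (i), $f(s)-s\ord_u(F,z)$ is bounded above as $s\to-\infty$. In case (ii), $f(s)-s\deg_wF$
is bounded above as $s\to+\infty$. Both claims follow from $f(s)\ge f(0)+sf'(0)$. In (iii) the flux
is $f'(s)$, for the function $f$ of $\GG(B,w)$.
\end{proof}

A \emph{step} with real vector $\sigma\ne0$ replaces $U$ by $U+\sigma\sigma\tr$ and keeps $V$ and
$\Omega$. Its \emph{information} is
\[
  \tfrac12\log(1+\sigma\tr U^{-1}\sigma)=\tfrac12\log\bigl(\det(U+\sigma\sigma\tr)/\det U\bigr).
\]
A step with vector $i\sigma$ does the same to $V$.

\subsection{Interlacing weights}

\begin{lemma}\label{lem:model}
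Let $1\le w_1<u_1<w_2<\dots<w_m<u_m\le2N$, with consecutive differences at least $1$, and let
$\ell\in\{1,2\}$. There is an upper triangular matrix $B$ such that $\GG(B,u)=(U,U;\Omega)$ has the
following properties.
\begin{itemize}
\item $1+\one\tr U^{-1}\one=\prod_j(u_j/w_j)^\ell$.
\item If $\ell=2$, the state $(U+\one\one\tr,U;\Omega)$ has growth $w$.
\item If $\ell=1$, the state $(U+\one\one\tr,U+\one\one\tr;\Omega)$ has growth $w$. It equals
  $\GG(B^+,w)$ for a lower triangular matrix $B^+$.
\end{itemize}
The matrices $B$ and $B^+$ depend continuously on $(u,w)$. Their entries, and the inverses of their
diagonal entries, are bounded by $N^{O(1)}$.
\end{lemma}

\begin{proof}
Put $\lambda_j=1/u_j$ and $\mu_j=1/w_j$. Let $\psi(x)\in\R^m$ have the coordinates
\[
  \psi_i(x)=\frac1{x-\lambda_i}\prod_{j>i}\frac{x-\mu_j}{x-\lambda_j},
  \qquad\text{and write}\qquad\psi(x)=\sum_j\frac{f_j}{x-\lambda_j}.
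\]
The vectors $f_j$ are the columns of an invertible upper triangular matrix, and $\sum f_j=\one$.
The vectors $\psi(\mu_k)$ are the columns of an invertible lower triangular matrix. Next,
\begin{equation}\label{eq:sec}
  \prod_k\frac{x-\mu_k^\ell}{x-\lambda_k^\ell}=1-\sum_j\frac{\kappa_j}{x-\lambda_j^\ell},\qquad
  \text{where}\quad
  \kappa_j=(\mu_j^\ell-\lambda_j^\ell)\prod_{k\ne j}\frac{\lambda_j^\ell-\mu_k^\ell}{\lambda_j^\ell-\lambda_k^\ell}.
\end{equation}
The intervals $[\lambda_k,\mu_k]$ are disjoint, so $\kappa_j>0$. Let $B$ have the columns
$(\lambda_j^{\ell-1}/\kappa_j)^{1/2}f_j$. Then $\one\tr U^{-1}\one=\sum\kappa_j\lambda_j^{-\ell}$,
and \eqref{eq:sec} at $x=0$ gives the first property.

Real vectors $p,q$ give solutions $P=p\cos(t/\mu+\vartheta)$, $Q=q\sin(t/\mu+\vartheta)$ of the
flow of a state $(U',V';\Omega)$ when $U'\Omega^{-1}q=\mu p$ and $V'\Omega^{-1}p=\mu q$. We have
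\[
  U\Omega^{-1}f_j=\lambda_jf_j,\qquad\one\tr\Omega^{-1}f_j=\kappa_j\lambda_j^{1-\ell},\qquad
  \sum_j\frac{\kappa_j}{\mu_k^\ell-\lambda_j^\ell}=1 .
\]
So for the two states in the lemma, these equations hold with $\mu=\mu_k$ and
\[
  p=q=\tfrac12\psi(\mu_k)\quad(\ell=1),\qquad
  p=\sum_j\frac{\mu_kf_j}{\mu_k^2-\lambda_j^2},\quad
  q=\sum_j\frac{\lambda_jf_j}{\mu_k^2-\lambda_j^2}\quad(\ell=2).
\]
The $m$ frequencies $w_k$ are distinct, so these solutions span all solutions. In $P+iQ$, the
coefficient of $e^{iw_kt}$ is a multiple of $p+q=\psi(\mu_k)$, whose $j$-th coordinate vanishes for
$j<k$. The other terms $e^{-iw_kt}$ decay along $t=-is$ as $s\to+\infty$. This gives growth $w$.

For $\ell=1$, the $\psi(\mu_k)$ are eigenvectors of $(U+\one\one\tr)\Omega^{-1}$ with distinct
eigenvalues $\mu_k$. So they are orthogonal for the form $\Omega^{-1}$. Their squared norms are
$\sum_j\kappa_j(\mu_k-\lambda_j)^{-2}$, and after normalisation they are the columns of $B^+$.

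Finally, the numbers $\lambda_j^\ell,\mu_j^\ell$ lie in $(0,1]$ at mutual distances at least
$(2N)^{-4}$. Let $x$ be one of them and let $J$ be any set of indices other than that of $x$. Then
\[
  \Bigl|\log\prod_{j\in J}\frac{x-\mu_j^\ell}{x-\lambda_j^\ell}\Bigr|
  \le\sum_{j\in J}\int_{\lambda_j^\ell}^{\mu_j^\ell}\frac{dx'}{|x-x'|}\le8\log2N ,
\]
because the intervals are disjoint. Applied with $\ell=1$ and $\ell=2$, this gives all the bounds.
\end{proof}

\subsection{The chain of states}\label{ss:chain}
Let $u$ range over the box $|u_i-a_i|\le\eps d_1/2$, and put $w=e^{-\eps}u$ and $w'=e^\eps d$. By
\eqref{eq:hyp} and \eqref{eq:red}, in each of the sequences
\[
  w_1<u_1<w_2<\dots<u_m,\qquad w'_1<w_1<w'_2<\dots<w_m
\]
consecutive terms have ratio at least $e^\eps$, hence difference at least $\eps d_1$. Apply
Lemma~\ref{lem:model} to $(u,w)$ with $\ell=1$, which gives $B$ and $B^+$. Apply it also to
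$(w,w')$ with $\ell=2$, which gives an upper triangular matrix $B'$. Put
\[
  I_0=\tfrac12m\eps=\tfrac1{20},\qquad I_1=\sum_i\log\frac{w_i}{w_i'}=I-2m\eps,\qquad
  r_0=r_*e^{I_0},\qquad r_1=r_*e^{I_1},\qquad Y=r_0\diag(y_i).
\]
Then $I_1\le\log2N$, and \eqref{eq:red} gives
\begin{equation}\label{eq:I1}
  I_1\ge\tfrac12\log m+4 .
\end{equation}
Rescaling the coordinates does not affect growth, decay or information. Hence:
\begin{itemize}
\item $\GG(YB,u)$ has decay $u$. The steps with vectors $r_0y$ and $ir_0y$, each of information
  $I_0$, turn it into $\GG(YB^+,w)$.
\item The step with vector $r_1\omega\one$, of information $I_1$, turns $\GG(r_1\omega B',w)$ into
  a state of growth $e^\eps d$.
\end{itemize}

We join these two pieces by a choice of $u$. Put $B_1=YB^+e^{u/2}$ and $B_2=r_1\omega B'e^{-u/2}$.
Since $u$ is a positive multiple of $w$, Lemma~\ref{lem:flux}(iii) shows that the flux does not
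decrease from $\GG(YB^+,w)$ to $\GG(B_1,w)$, nor from $\GG(B_2,w)$ to $\GG(r_1\omega B',w)$. We want
$|(B_2)_{ii}|=e^\eta|(B_1)_{ii}|$ for all $i$, that is,
\[
  u_i=-\log|y_i|+\log\Bigl|\frac{r_1\omega B'_{ii}}{r_0B^+_{ii}}\Bigr|-\eta .
\]
The right side is continuous in $u$. It is $a_i+O(\log N)$ by \eqref{eq:sol} at $v_0$ and
Lemma~\ref{lem:model}. For large $C$ it therefore maps the box into itself, and Brouwer's theorem
gives a solution. We fix this $u$.

For $j\ne i$ and $k=1,2$, triangularity gives
\[
  |(B_k)_{ij}/(B_k)_{ii}|\le N^{O(1)}e^{-|u_i-u_j|/2}\le\eta^2 ,
\]
again for large $C$. Write $\GG(B_k,w)=(U_k,U_k;\Omega_k)$. As quadratic forms, $\Omega_k$ and
$U_k$ are then within factors $e^{\pm\eta}$ of $\diag((B_k)_{ii}^2)$ and
$\diag((B_k)_{ii}^2/w_i)$. Therefore
\[
  \Omega_1\le\Omega_2,\qquad U_1\le U_2\le e^{4\eta}U_1 .
\]
Decompose $U_2-U_1$ into at most $m$ terms $\sigma\sigma\tr$. Then at most $2m$ steps, of total
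information at most $4m\eta$, lead from $\GG(B_1,w)$ to $(U_2,U_2;\Omega_1)$. Replacing $\Omega_1$
by $\Omega_2$ does not decrease the flux.

We have built a chain from a state of decay $u$ to a state of growth $e^\eps d$. It consists of at
most $2m+3$ steps and of moves that do not decrease the flux at any point. Every state
$(U,V;\Omega)$ in the chain satisfies $\Omega\le2NU$ and $\Omega\le2NV$.

\subsection{From Gaussians to lattice points}
Let $\varphi_r$ be the centred Gaussian density on $\R^n$ with variance $r^2$ in each coordinate.
Given $r,J>0$, put
\begin{equation}\label{eq:s}
  s^2=\frac{(1-\eta)r^2}{e^{2J}-1},\qquad T^2=r^2+s^2,\qquad\text{so that}\qquad
  (1-\eta)T^2\le s^2e^{2J}.
\end{equation}
A random vector $c\in\R^n$ with law $\nu$ is \emph{$(r,J)$-smooth} if
$\|\nu*\varphi_s-\varphi_T\|_1=O(\eta^2)$.

\begin{lemma}\label{lem:step}
Let $\GG\to\GG'$ be a step of the chain, with real or imaginary vector $\sigma$ and information
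$J$. If $c$ is $(r,J)$-smooth, then for every $z$
\[
  \E\,\Phi_\GG(z+\sigma\otimes c/r)=\Phi_{\GG'}(z)+O(N\eta\deg F).
\]
\end{lemma}

\begin{proof}
By symmetry we may take $\sigma$ real. Let $\GG=(U,V;\Omega)$ and $\lambda=\eta/(2N)$, and let
$\Psi$ be the flux of $(\lambda\Omega,\lambda\Omega;\Omega)$. This state has growth
$\lambda^{-1}\one$, so $0\le\Psi\le\lambda^{-1}\deg F$. We have $V\ge\lambda\Omega$ and, by the
Cauchy--Schwarz inequality,
\[
  U-\lambda\Omega\ge(1-\eta)U\ge(1-\eta)\frac{\sigma\sigma\tr}{\sigma\tr U^{-1}\sigma}
  =\frac{s^2}{r^2}\sigma\sigma\tr .
\]
So $\Phi_\GG(z)=\E\,\Psi(z+Z'+\sigma\otimes x/r)$, where $x$ has density $\varphi_s$ and $Z'$ is an
independent Gaussian matrix. The same formula with $\varphi_T$ in place of $\varphi_s$ gives
$\Phi_{\GG'}(z)$. The error is therefore $O(\eta^2\sup\Psi)$.
\end{proof}

Let $\varphi_r^*$ be the restriction of $\varphi_r$ to the shell
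$\bigl|\|x\|^2/(nr^2)-1\bigr|\le\eta$. We shall use
\[
  \varphi_r^*\le(2\pi er^2)^{-n/2}e^{\eta n/2},\qquad
  \|\varphi_r-\varphi_r^*\|_1\le\frac2{n\eta^2}=2N^{-80},\qquad
  \operatorname{vol}\{\|x\|\le r\sqrt n\}\le(2\pi er^2)^{n/2}.
\]

\begin{lemma}\label{lem:soft}
Let $f$ be a finite sum of pairwise independent random functions on $\R^n$ with values in $[0,f_0]$,
where $f_0=(2\pi eT^2)^{-n/2}e^{-2\eta n}$. If $\|\E f-\varphi_T\|_1\le\eta'$ and
$N^{-80}\le\eta'\le1$, then $\E\|f-\varphi_T\|_1=O(\eta')$.
\end{lemma}

\begin{proof}
The variance of $f(x)$ is at most $f_0\,\E f(x)$. Let $\mathcal B$ be the ball
$\|x\|^2\le(1+\eta)nT^2$. By the Cauchy--Schwarz inequality, the integral of $\E|f-\E f|$ over
$\mathcal B$ is at most $(2f_0\operatorname{vol}\mathcal B)^{1/2}\le e^{-\eta n/2}$. Its integral
outside $\mathcal B$ is at most twice that of $\E f$, which is $O(\eta')$.
\end{proof}

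\begin{lemma}\label{lem:lattice}
Let $I_0,I_1,\dots$ be at most $3N$ numbers in $(0,\log2N]$, and put $r_j=r_*e^{I_j}$. There are
independent random vectors $c_j\in\Z^n$ with $\|c_j\|\le2r_j\sqrt n$ and the following properties.
\begin{itemize}
\item[(i)] $c_j$ is $(r_j,I_j)$-smooth.
\item[(ii)] $c_j$ takes at most $e^{n(I_j+8\eta)}$ values, each with probability at most
  $e^{-nI_j}$.
\item[(iii)] Let $j\ge1$ and $l\in\Z$, $|l|\le N$. Outside an event of probability at most
  $\eta^2$, the vector $c_j+lc_0$ takes at most $\exp\bigl(n(I_j+l^2e^{2I_0-2I_j}+8\eta)\bigr)$
  values.
\item[(iv)] Each $c_j$ lies in a fixed coset of one lattice $\Lambda$, whose nonzero vectors have
  length at least $r_*\sqrt n/2$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a prime $p\in[N^{300},2N^{300}]$ and an integer $k$ with
\[
  e^{4\eta n}\le p^{-k}(2\pi er_*^2)^{n/2}\le e^{5\eta n}.
\]
Take $\mathsf H\in\mathbb F_p^{k\times n}$ and $h_j\in\mathbb F_p^k$ uniformly and independently.
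Let $\Lambda\subset\Z^n$ be the kernel of $\mathsf H$, and put
\[
  \nu_j=p^k\sum_{c\in\Z^n,\ \mathsf Hc=h_j}\varphi_{r_j}^*(c)\,\delta_c .
\]
The integer points of the shell are distinct modulo $p$. So the events $\mathsf Hc=h_j$ are
pairwise independent, each of probability $p^{-k}$.

Even conditionally on $\mathsf H$, the mean of $\nu_j$ is $\sum_c\varphi_{r_j}^*(c)\delta_c$. This
measure is within $O(N^{-80})$ of the law of a $\varphi_{r_j}$-Gaussian rounded to the nearest
integer point, because $\varphi_{r_j}$ varies by a factor $1+O(n/r_*)$ on each unit cube meeting
the shell. Let $s,T$ be given by \eqref{eq:s} for $(r_j,I_j)$. Then $s\ge r_*/2$, so rounding
changes the convolution with $\varphi_s$ by $O(\sqrt n/r_*)$ in $L^1$. Thus $f=\nu_j*\varphi_s^*$
satisfies $\|\E f-\varphi_T\|_1=O(N^{-80})$. Since $r_j^2s^2\ge(1-\eta)r_*^2T^2$, each term of $f$
is at most
\[
  p^k(2\pi er_j^2)^{-n/2}(2\pi es^2)^{-n/2}e^{\eta n}\le(2\pi eT^2)^{-n/2}e^{-2\eta n}.
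\]
Lemma~\ref{lem:soft} gives $\E\|f-\varphi_T\|_1=O(N^{-80})$. The expected number of atoms of
$\nu_j$ is at most $e^{n(I_j+6\eta)}$, and each atom has mass at most $e^{-n(I_j+3\eta)}$.

For $j\ge1$ the measures $\nu_0,\nu_j$ are independent given $\mathsf H$. By Chebyshev's inequality,
the set $|c_0\cdot c_j|>\eta nr_0r_j$ has expected $\nu_0\otimes\nu_j$-mass $O(N^{-80})$. Off this
set, $c=c_j+lc_0$ satisfies
\[
  \|c\|^2\le(1+2\eta)\,n\,(r_j^2+l^2r_0^2),\qquad\mathsf Hc=h_j+lh_0 .
\]
The expected number of such integer points is at most $\exp(n(I_j+l^2r_0^2/r_j^2+7\eta))$. Finally,
the expected number of nonzero vectors of $\Lambda$ shorter than $r_*\sqrt n/2$ is at most
$2^{-n}e^{6\eta n}$.

We have bounded the means of $O(N^2)$ nonnegative quantities. By Markov's inequality, there is a
choice of $\mathsf H$ and the $h_j$ for which none exceeds $N^3$ times its bound. Then each $\nu_j$
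has total mass $1+O(N^{-77})$. We normalise it and take it as the law of $c_j$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:zero}}\label{ss:proofzero}
Number the steps of the chain so that step $0$ has vector $r_0y$ and step $1$ has vector
$r_1\omega\one$. Let $\sigma_j$ and $I_j$ be the vector and the information of step $j$, and take
the $c_j$ from Lemma~\ref{lem:lattice}. Put
\[
  \gamma=\sum_j\sigma_j\otimes c_j/r_j=y\otimes c_0+\omega\one\otimes c_1+\zeta .
\]
The matrix $\zeta$ collects the steps $j\ge2$, so it takes at most $\exp(n(I_0+O(m\eta)))$ values.
Following the chain with Lemmas~\ref{lem:flux} and~\ref{lem:step}, we find for every $F\ne0$ that
\begin{equation}\label{eq:mean}
  \E\ord_u(F,\gamma)\le\bigl(e^\eps+O(N^2\eta)\bigr)\deg_dF .
\end{equation}

Let $\Gamma$ be the family of these points, indexed by the values of $(c_0,c_1,\zeta)$ outside the
exceptional event of Lemma~\ref{lem:lattice}(iii) for $c_1+c_0$. Take $c=c_0$. Then (a) and (b)
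hold, since $I_1+2I_0=I-m\eps$. The matrix in (c) is determined by $(c_1,\zeta)$ or by
$(c_1+c_0,\zeta)$. So (c) holds, since $I_1+I_0=I-\frac32m\eps$, and
$e^{2I_0-2I_1}\le\eps/200$ by \eqref{eq:I1}.

By \eqref{eq:mean}, no $F\ne0$ with $\deg_dF\le L$ has order at least $Le^{\eps+N^{-6}}$ at all
points of $\Gamma$. Hence the matrix in (d) has full column rank, say $R_0$.

It remains to make the values of $\zeta$ integral. Regard all their entries as independent
variables. Some $R_0\times R_0$ minor is then a nonzero polynomial of degree at most $R_0L$. By the
Schwartz--Zippel lemma with multiplicities \cite{DKSS13}, the mean multiplicity of a nonzero
polynomial on a grid $S\times\dots\times S$ is at most its degree divided by $\#S$. So at some
point with coordinates in $\{1,\dots,2L\}$ our minor has multiplicity at most $R_0/2$. The corank
of a square matrix at a point is at most the multiplicity of its determinant there. We give $\zeta$
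these integer values. This proves (d) and keeps (a)--(c). \qed

\section{Proof of Theorem~\ref{thm:P}}\label{sec:det}

Put $M=mn$. The number of columns in Proposition~\ref{prop:zero}(d) is at least the volume of the
simplex $\langle d,\alpha\rangle\le L$. So there is a nonzero minor $\mathcal D\in K$ of size
\begin{equation}\label{eq:R}
  R\ge\frac{L^M}{2\,M!\,(d_1\cdots d_m)^n}.
\end{equation}
A bar denotes a mean over its rows or its columns. Put
$\chi=\overline{|\alpha|}-\overline{|\beta|}$. Since nonzero entries have $\beta\le\alpha$, we have
$\chi\ge0$. Choose $h=O(\log N)$ with $h\ge\log N$ and $|u_i-a_i|\le h$ for all $i$.

\subsection{Mean weights}

\begin{lemma}\label{lem:gibbs}
Let $w\in[1,3N]^m$. Suppose that in a set of $R$ distinct pairs $(\gamma',\beta')$, where $\beta'$
is a multi-index, the first component takes at most $e^{nJ}$ values. Then
\[
  \overline{\langle w,\beta'\rangle}\ge
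  L\exp\Bigl(\frac1m\Bigl(\sum_i\log\frac{w_i}{d_i}-J\Bigr)\Bigr)-LN^{-20}.
\]
\end{lemma}

\begin{proof}
For a uniformly chosen pair, $\beta'$ has entropy at least $\log R-nJ$. Add to it a uniform point
of the unit cube. This gives a density on $\R_{\ge0}^M$ with the same entropy and with mean weight
$E\le\overline{\langle w,\beta'\rangle}+3NM$. Among such densities a product of exponential laws
has the largest entropy, so
\[
  \log R-nJ\le M\log(eE/M)-n\sum_i\log w_i .
\]
Insert \eqref{eq:R} and $M!\le eM(M/e)^M$, and note that $(2eM)^{-1/M}\ge1-N^{-90}$.
\end{proof}

We first bound $\chi$. Apply the lemma to the columns, with $w_i=d_i-h$ and $J=0$. Apply it also to
the rows, with $w_i=u_i+h$ and Proposition~\ref{prop:zero}(a). Comparing with
$\langle d,\alpha\rangle\le L$ and $\langle u,\beta\rangle<Le^{\eps+N^{-6}}$, we get
\[
  h\,\overline{|\alpha|}\le\frac Lm\sum_i\frac h{d_i-h}+O(LN^{-6}),\qquad
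  h\,\overline{|\beta|}\ge\frac Lm\sum_i\frac h{u_i+h}-O(LN^{-6}).
\]
For large $C$ we have $u_i+h\le d_{i+1}+2h\le d_{i+2}-h$. So the difference telescopes, and
\begin{equation}\label{eq:chi}
  h\chi\ll\frac{Lh}{md_1}+LN^{-6}\ll\frac{L\eps^2}C+LN^{-6}.
\end{equation}

\subsection{Local estimates}
Fix a place $v$, and split each point as $\gamma=\gamma'+\gamma''$, where
\[
\begin{array}{lll}
  \gamma'=\omega_v\one\otimes c+g,&\gamma''=(y-\omega_v\one)\otimes c&\text{if }\theta_v>0,\\[2pt]
  \gamma'=y\otimes c,&\gamma''=g&\text{if }\theta_v\le0 .
\end{array}
\]
Expand each row by
\[
  \binom\alpha\beta\gamma^{\alpha-\beta}=\sum_{\beta'\ge\beta}
  \binom{\beta'}\beta\gamma''^{\,\beta'-\beta}\cdot\binom\alpha{\beta'}\gamma'^{\,\alpha-\beta'} .
\]
By multilinearity, $\mathcal D$ is a sum over the choices of one $\beta'$ for each row. A choice
contributes zero if two rows receive the same pair $(\gamma',\beta')$. Expanding the remaining
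determinants, we write $\mathcal D$ as a combination of products
\[
  \prod_{\text{rows}}\gamma''^{\,\beta'-\beta}\gamma'^{\,\alpha-\beta'},\qquad\beta\le\beta'\le\alpha,
\]
in which the $R$ pairs $(\gamma',\beta')$ are distinct and each column $\alpha$ occurs once. The
coefficients are integers. Their absolute values add up to at most $R!\,(2L)^{R\chi}$, because
$\sum_{\beta'}\binom{\beta'}\beta\binom\alpha{\beta'}\le(2L)^{|\alpha|-|\beta|}$.

Suppose that $\theta_v>0$. Lemma~\ref{lem:gibbs} and Proposition~\ref{prop:zero}(c) give
$\overline{\langle u,\beta'\rangle}\ge Le^{3\eps/2-\eps^2/10}-LN^{-20}$. Hence every product has
\[
  \overline{\langle a,\beta'-\beta\rangle}\ge\overline{\langle u,\beta'-\beta\rangle}-h\chi
  \ge Le^\eps\Bigl(\frac\eps2-\frac{\eps^2}{10}\Bigr)-O(LN^{-6})-h\chi
  \ge L\Bigl(\frac\eps2+\frac{\eps^2}3\Bigr)-h\chi .
\]
Suppose that $\theta_v\le0$. Lemma~\ref{lem:gibbs} and Proposition~\ref{prop:zero}(b) give
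\[
  \overline{\langle d,\alpha-\beta'\rangle}\le L(1-e^{-\eps/2})+O(LN^{-6})
  \le L\Bigl(\frac\eps2+\frac{\eps^2}{12}\Bigr).
\]
By \eqref{eq:sol} we conclude that
\[
  \frac{\log|\mathcal D|_v}R\le
  \begin{cases}
    -\theta_v\bigl(L(\eps/2+\eps^2/3)-h\chi\bigr)+E_v&(\theta_v>0),\\
    |\theta_v|\,L(\eps/2+\eps^2/12)+E_v&(\theta_v\le0),
  \end{cases}
\]
where $E_v=0$ at the finite places and $E_v=\log R+O(\chi\log N)$ at the infinite ones.

\subsection{The product formula}
Multiply by $n_v$ and sum over $v$. Since $\mathcal D\ne0$ and $\sum n_v\theta_v=0$,
\[
  \tfrac14\Theta L\eps^2\le\Theta h\chi+\log R+O(\chi\log N).
\]
We have $\Theta\ge1/H$ and $\log R\le M\log(L+1)\le LN^{-6}$. With \eqref{eq:chi} this yields
$\eps^2\ll\eps^2/C+N^{-6}$. As $\eps\ge1/(10N)$ and $N\ge C$, this is false for large $C$. So
\eqref{eq:red} is impossible, and Theorem~\ref{thm:P} is proved. \qed

\section{Quadratic irrationals: proof of Theorems A and C}\label{sec:A}

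\subsection{The solutions}\label{ss:sol}
Let $\xi$ be a real algebraic number of degree $D\ge2$, and let $K\subset\CC$ be the Galois closure
of $\Q(\xi)$. Choose a positive integer $q$ such that $q\xi/2$ is an algebraic integer, and put
$\xi^*=q(b-1)\xi$. Let $k_1<k_2<\cdots$ be the positions $k\ge1$ with $\xi_k\ne\xi_{k+1}$. Modulo
$\Z$ we have $(b-1)\xi\equiv\sum_{k\ge1}(\xi_{k+1}-\xi_k)b^{-k}$. Hence
\[
  y_i:=q\sum_{k\ge k_{i+1}}(\xi_{k+1}-\xi_k)b^{-k}=\xi^*-x_i,\qquad x_i\in b^{-k_i}\Z .
\]
For $k=k_{i+1}$ we have $y_i=qb^{-k}\bigl((b-1)\{b^k\xi\}-\xi_k\bigr)$. The last factor is at least
$1/b$ if $\xi_{k+1}>\xi_k$, and at most $-1/b$ if $\xi_{k+1}<\xi_k$. Its modulus is less than $b$.
Put
\[
  d_i=k_i\log b,\qquad a_i=k_{i+1}\log b-\log(qb),\qquad\theta_v=\frac{\log|b|_v}{\log b}.
\]
Then $b^{-2}e^{-a_i}\le|y_i|\le e^{-a_i}$, and $|y_i|_v\le e^{-\theta_vd_i}$ at the finite places.
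For each infinite place $v$ there is a conjugate $\xi_v^*$ of $\xi^*$ with
$|\xi_v^*-x|_v=|\xi^*-x|$ for all rational $x$. So $y_i$ is a solution of type $(d_i,a_i)$ of the
system with targets $\omega_v=\xi^*-\xi_v^*$, for some $H=H(\xi,b)$. Liouville's inequality gives
$k_{i+1}\ll k_i$.

\subsection{The count}\label{ss:count}

\begin{proof}[Proof of Theorem A]
For $D=2$ there is one nonzero target, and it is real. Let $N$ be large and put
$t=\nbdc(N,\xi,b)$, so that $k_t\le N<k_{t+1}$ and $a_t\le N^2$. Put $X=4Ct\log N$, with $C$ from
Theorem~\ref{thm:P}. If $k_t<X$, then $N\ll X$ and we are done. Otherwise let $j$ be the least
index with $k_j\ge X$. Then $k_j\ll X$, and
\[
  \prod_{i=j}^t\frac{a_i}{d_i}=\frac{k_{t+1}}{k_j}\prod_{i=j}^t\bigl(1-O(1/X)\bigr)\gg\frac NX .
\]
Discard the indices with $a_i\le d_i$, which does not decrease the product. The others satisfy
\eqref{eq:hyp} with $N^2$ in place of $N$. So the product is at most $100\sqrt t$, and
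$N\ll t^{3/2}\log N$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Suppose that the sum $\xi$ is a quadratic irrational. There is a constant $j_0$ such that $b^j\xi$
is within $b^{-2}$ of an integer whenever $n_i\le j\le n_{i+1}-j_0$. For these $j$ we have
$\xi_{j+1}=\xi_{j+2}$. Hence $\nbdc(n_k,\xi,b)\ll k$, and Theorem~A gives $n_k\ll k^{3/2}\log k$,
contrary to the hypothesis.
\end{proof}

\section{Higher degree: proof of Theorem B}\label{sec:B}

We use Schmidt's theorem \cite{Sch70}: if $\omega_1,\dots,\omega_\rho$ are real algebraic numbers,
linearly independent over $\Q$, and $\delta>0$, then
$|\sum x_k\omega_k|\gg\|x\|^{1-\rho-\delta}$ for all nonzero $x\in\Z^\rho$. In this section the
constants depend on all the fixed data and on $\delta$, and they are not effective.

\begin{theorem}\label{thm:gen}
Let $G^+\subset\R$ and $G^-\subset i\R$ be additive groups of integers of $K$, each of rank at most
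$\rho$, with $G^+\ne0$. Put $\ell=2$ if $G^-=0$, and $\ell=1$ otherwise. Fix $H$, $\delta>0$ and a
system with targets in $G^++G^-$. There is $C$ such that solutions with \eqref{eq:hyp} satisfy
$\prod a_i/d_i\le C\,t^{(\rho+\delta)/\ell}$.
\end{theorem}

\begin{proof}
As $\rho/\ell\ge1/2$, the reduction in Section~\ref{sec:P} applies. It leads to \eqref{eq:red} with
$Cm^{(\rho+\delta)/\ell}$ in place of $100\sqrt m$. Section~\ref{sec:det} holds for arbitrary
targets, so it suffices to prove Proposition~\ref{prop:zero}. Only the end of the chain changes.

Let $(\omega_k)$ be the union of bases of $G^+$ and $G^-$. Put $A=A_0\sqrt m$ for a large constant
$A_0$, and $r=Ar_*$. Let $s_*$ be given by \eqref{eq:s} for $(r,\log A)$, and put
$r'^2=(r^2+s_*^2)\sum_k|\omega_k|^2$. In \S\ref{ss:chain}, apply Lemma~\ref{lem:model} to $(w,w')$
with the present $\ell$, and scale by $r'$ instead of $r_1\omega$. The chain then ends with a step
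with vector $r'\one$, followed, if $\ell=1$, by a step with vector $ir'\one$. Each has information
$J=\ell I_1/2$, and $e^J/A^{\rho+\delta}$ is as large as we please when $C$ is large.

Apply Lemma~\ref{lem:lattice} to the informations of the other steps, together with one number
$\log A$ for each $\omega_k$. Call the additional vectors $c^{(k)}$. We treat the real final step;
the imaginary one is the same after division by $i$. Let $X=\sum\omega_kc^{(k)}$, summed over the
$\rho'\le\rho$ basis elements of $G^+$.

Two distinct tuples $(c^{(k)})$ differ by vectors of $\Lambda$ of length $O(Ar_*\sqrt n)$. These
generate a lattice of rank at most $\rho$. A Minkowski reduced basis $(e_j)$ of it satisfies
$\|\sum x_je_j\|\asymp\max_j|x_j|\,\|e_j\|$ and $\|e_j\|\ge r_*\sqrt n/2$. So the differences have
integer coordinates $O(A)$ in this basis. By Schmidt's theorem, the two values of $X$ are at
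distance
\[
  \gg A^{1-\rho-\delta}r_*\sqrt n .
\]
Let $s,T$ be given by \eqref{eq:s} for $(r',J)$. Then $s\ll Ar_*e^{-J}$, so the corresponding
translates of $\varphi_s^*$ have disjoint supports. By Lemma~\ref{lem:lattice}(ii), the convolution
$\kappa$ of $\varphi_s^*$ with the law of $X$ satisfies
\[
  \kappa\le A^{-\rho'n}(2\pi es^2)^{-n/2}e^{\eta n/2}.
\]

Let $x$ be an independent centred Gaussian vector of variance $r'^2-r^2\sum\omega_k^2$, which is at
least $s_*^2\sum\omega_k^2$. By smoothness of the $c^{(k)}$, the density of $X+x$ is within
$O(\eta^2)$ of $\varphi_{r'}$. Take $W=\lceil A^{-\rho'n}e^{n(J+4\eta)}\rceil$ independent samples
$x_1,\dots,x_W$ of $x$. By \eqref{eq:s}, Lemma~\ref{lem:soft} applies to
$W^{-1}\sum_j\kappa(\cdot-x_j)$. So the samples can be fixed in such a way that $X+x'$ is
$(r',J)$-smooth, where $x'$ is uniformly distributed on them.

Use $X+x'$ in Lemma~\ref{lem:step}, and put the term $\one\otimes x'$ and its imaginary counterpart
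into $\zeta$. Then \eqref{eq:mean} holds for
\[
  \gamma=y\otimes c_0+\sum_k\omega_k\one\otimes c^{(k)}+\zeta ,
\]
where the sum now runs over both bases. Each final step contributes $\exp(n(J+O(\eta)))$ values, so
(a) and (b) hold as before. A target is $\sum l_k\omega_k$ with bounded integers $l_k$, and the
matrix in (c) is determined by $\zeta$ and the vectors $c^{(k)}+l_kc_0$. Remove the $O(1)$
exceptional events of Lemma~\ref{lem:lattice}(iii). The exponent in (c) then exceeds
$I-\frac32m\eps$ by $O(A^{-2}+m\eta)$, which is at most $\eps/100$ for large $A_0$. The proof of
(d) in \S\ref{ss:proofzero} is unchanged.
\end{proof}

\begin{proof}[Proof of Theorem B]
Take the system of \S\ref{ss:sol}. Let $G^+$ and $G^-$ be generated by the numbers
$(\omega_v+\overline{\omega_v})/2$ and $(\omega_v-\overline{\omega_v})/2$, respectively. These are
integers of $K$ by the choice of $q$. Both groups have rank at most $\rho=D_\infty-1$. We have
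$G^+\ne0$, since otherwise the trace of $\xi$ would be $D\xi$. We have $G^-=0$ exactly when $\xi$
is totally real. The argument of \S\ref{ss:count}, with Theorem~\ref{thm:gen}, gives
\[
  N\ll t^{1+(\rho+\delta)/\ell}\log N,\qquad t=\nbdc(N,\xi,b).
\]
In both cases $1+\rho/\ell=1/\tau$, and $\delta$ is arbitrary.
\end{proof}

\section{Remarks}

\begin{remark}\label{rem:sharp}
Theorem~\ref{thm:P} is sharp apart from the factor $100$. Let $x$ be the small root of
$x(1-x)=2^{-k}$, with $k$ large. Take $K=\Q(x)$, $\theta_v=\log|2|_v/\log2$, $H=2$, and the targets
$0$ and $1$ at the two real places. Put
\[
  y_i=\sum_{j\ge i}\binom{2i-1}jx^j(1-x)^{2i-1-j}\qquad(1\le i\le t).
\]
The conjugate of $y_i$ is $1-y_i$. So $y_i$ is a solution with $d_i=(i-\frac12)k\log2$ and
$a_i=-\log y_i=ik\log2+O(i)$. For fixed $t$ and large $k$, condition \eqref{eq:hyp} holds with
$N=tk$, and
\[
  \lim_{k\to\infty}\prod_{i=1}^t\frac{a_i}{d_i}=\prod_{i=1}^t\frac{2i}{2i-1}\ge\sqrt{\pi t}.
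\]
To pass $2/3$ along these lines one must therefore use more about the particular system, or relax
the condition $d_1\ge Ct\log N$. We do not know whether that condition is necessary.
\end{remark}

\begin{remark}\label{rem:blocks}
A repeated block of digits gives an approximation to $(1-b^{-s})\xi$ by a fraction whose
denominator is a power of $b$, where $s$ is the distance between the two occurrences. The targets
then vary with the approximation and have large height, and Theorem~\ref{thm:P} does not apply.
A version that tolerates such targets, as the main theorem of \cite{Ste26} tolerates varying
weights, would be a natural route to a bound $n^{1+c}$ for the number of blocks of length $n$. We
have not been able to prove one.
\end{remark}

\begin{thebibliography}{DKSS13}

\bibitem[AF12]{AF12} B.~Adamczewski and C.~Faverjon, Chiffres non nuls dans le d\'eveloppement en
base enti\`ere des nombres alg\'ebriques irrationnels, \emph{C. R. Math. Acad. Sci. Paris} 350
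(2012), 1--4.

\bibitem[BBCP04]{BBCP04} D.~H. Bailey, J.~M. Borwein, R.~E. Crandall and C.~Pomerance, On the
binary expansions of algebraic numbers, \emph{J. Th\'eor. Nombres Bordeaux} 16 (2004), 487--518.

\bibitem[BL70]{BL70} E.~Bombieri and S.~Lang, Analytic subgroups of group varieties,
\emph{Invent. Math.} 11 (1970), 1--14.

\bibitem[Bo50]{Bo50} \'E.~Borel, Sur les chiffres d\'ecimaux de $\sqrt2$ et divers probl\`emes de
probabilit\'es en cha\^{\i}ne, \emph{C. R. Acad. Sci. Paris} 230 (1950), 591--593.

\bibitem[BE08]{BE08} Y.~Bugeaud and J.-H. Evertse, On two notions of complexity of algebraic
numbers, \emph{Acta Arith.} 133 (2008), 221--250.

\bibitem[DKSS13]{DKSS13} Z.~Dvir, S.~Kopparty, S.~Saraf and M.~Sudan, Extensions to the method of
multiplicities, with applications to Kakeya sets and mergers, \emph{SIAM J. Comput.} 42 (2013),
2305--2328.

\bibitem[Er88]{Er88} P.~Erd\H{o}s, On the irrationality of certain series: problems and results,
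in \emph{New Advances in Transcendence Theory}, Cambridge Univ. Press, 1988, 102--109.

\bibitem[EF13]{EF13} J.-H. Evertse and R.~G. Ferretti, A further improvement of the Quantitative
Subspace Theorem, \emph{Ann. of Math.} 177 (2013), 513--590.

\bibitem[Go73]{Go73} G.~H. Golub, Some modified matrix eigenvalue problems, \emph{SIAM Rev.} 15
(1973), 318--334.

\bibitem[Ka12]{Ka12} H.~Kaneko, On the number of digit changes in base-$b$ expansions of algebraic
numbers, \emph{Unif. Distrib. Theory} 7 (2012), 141--168.

\bibitem[La94]{La94} M.~Laurent, Linear forms in two logarithms and interpolation determinants,
\emph{Acta Arith.} 66 (1994), 181--199.

\bibitem[Laz96]{Laz96} R.~Lazarsfeld, Lengths of periods and Seshadri constants of abelian
varieties, \emph{Math. Res. Lett.} 3 (1996), 439--447.

\bibitem[Lo97]{Lo97} H.-A. Loeliger, Averaging bounds for lattices and linear codes, \emph{IEEE
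Trans. Inform. Theory} 43 (1997), 1767--1773.

\bibitem[Lu05]{Lu05} F.~Luca, $.121221222\ldots$ is not quadratic, \emph{Rev. Mat. Complut.} 18
(2005), 353--362.

\bibitem[OAI26]{OAI26} OpenAI, The irrationality exponent of $\pi$ is $2$, preprint, September
2026.

\bibitem[Ri57]{Ri57} D.~Ridout, Rational approximations to algebraic numbers, \emph{Mathematika} 4
(1957), 125--131.

\bibitem[Sch70]{Sch70} W.~M. Schmidt, Simultaneous approximation to algebraic numbers by rationals,
\emph{Acta Math.} 125 (1970), 189--201.

\bibitem[Ste26]{Ste26} R.~Stephan, The Evertse--Ferretti interval result for a set of weights, and
the exponent $1/2$ in three complexity bounds, arXiv:2611.16536.

\bibitem[Va17]{Va17} J.~Vandehey, On the binary digits of $\sqrt2$, arXiv:1711.01722.

\bibitem[Wy75]{Wy75} A.~D. Wyner, The common information of two dependent random variables,
\emph{IEEE Trans. Inform. Theory} 21 (1975), 163--179.

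\bibitem[Yu26]{Yu26} Y.-K. Yu, Ridout's theorem for $\pi$, arXiv:2612.11441.

\end{thebibliography}

\end{document}
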